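# Bethe strings and the two-time distribution of the KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the KPZ equation with narrow wedge initial data and find the joint distribution of its heights at one point and two arbitrary finite times. The answer is a convergent series of integrals of Gamma functions. The derivation uses a composite model of $q$-bosons, in which the sum over Bethe roots collapses to a sum over strings.

## 1 Introduction

The Kardar–Parisi–Zhang (KPZ) equation is the basic continuum model of random growth. Its narrow wedge solution is $\log Z(t,x)$, where
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\dot W,\qquad Z(0,x)=\delta(x),$$
and $\dot W$ is space-time white noise. The one-point distribution has been known for every $t$ since 2010 [2, 3].

Distributions at several times are much harder. Exact formulas exist for determinantal models and their scaling limit [4], but they describe the KPZ equation only at infinite times. Its two-time distribution was approached by the replica Bethe ansatz in [5, 6]. The closest result is due to De Nardis and Le Doussal [6], who kept a single string on the first time interval. This gives, non-rigorously, the tail in which the first height is large. Rigorous two-time correlation exponents were found in [7]. To our knowledge, the full distribution at finite times has remained open (see also the review [8]).

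Our approach is suggested by Slavnov's treatment of the attractive Bose gas [1]. There the system is cut into two parts (the composite model of [9]), and the statistics of the number of particles in one part is written as a sum over partitions of Bethe roots. On a string almost all partitions drop out, and the survivors are Gamma functions of the ends of the string. We show that the two-time distribution is also such a counting statistics, now for $q$-bosons, and that it admits a similar reduction to strings.

To state the result, call a *block* $A$ of charge $\omega\in\{0,1\}$ a collection of variables $z_1,\dots,z_{m+\omega}$ and $w_1,\dots,w_m$. We denote them all by $v_i$, and put $e_i=1$ for the $z$'s and $e_i=-1$ for the $w$'s. Let
$$\mathcal W(A)=\prod_{i\ne j}\Gamma(v_i-v_j)^{-e_ie_j},\qquad \mathcal C(A,B)=\prod_{i\in A,\,j\in B}\Gamma(v_i+v_j)^{e_ie_j},$$
$$\int F\,d\mathsf m^\omega_{\tau,h}(A)=\sum_{m\ge0}\frac1{m!\,(m+\omega)!}\int F\,\mathcal W(A)\prod_i e^{e_i(\tau v_i^3/6-hv_i)}\frac{dv_i}{2\pi \mathrm i}.\tag{1.1}$$
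The contours are $z=\frac12+\mathrm iy$ and $w=\frac1{4(1+y^2)}+\mathrm iy$, with $y\in\mathbb R$ increasing. For $0<t_1<t_2$ set $\tau_1=t_1$, $\tau_2=t_2-t_1$ and
$$S(h_1,h_2)=\int\frac{\mathcal C(A,A')\,\mathcal C(B,B')}{\mathcal C(A,B)\,\mathcal C(A',B')}\,d\mathsf m^1_{\tau_1,h_1}(A)\,d\mathsf m^1_{\tau_1,h_1}(A')\,d\mathsf m^0_{\tau_2,h_2}(B)\,d\mathsf m^0_{\tau_2,h_2}(B').\tag{1.2}$$

**Theorem.** *Let $H_j=\log Z(t_j,0)+t_j/24$. For every $r\in\mathbb R$ and every continuous compactly supported $f$,*
$$\mathbb E\Big[f(H_1)\exp\big(-e^{H_2-r}\big)\Big]=\int_{\mathbb R}f(h)\,S(h,r-h)\,dh.\tag{1.3}$$
*Each integral in (1.2) converges absolutely. The term with $n$ variables in $A\cup B$ and $n'$ variables in $A'\cup B'$ is $O\big(\exp(-n^{1.01}-n'^{\,1.01})\big)$, locally uniformly in $h_1,h_2$.*

Formula (1.3) is a Laplace transform in $e^{H_2}$, so it determines the law of $(H_1,H_2)$. By shear invariance it covers any two points on a ray $x=ct$, after $c^2t_j/2$ is added to $H_j$.

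Factors of the type $\mathcal C$ already occur at equal times, where they are a known obstacle to convergence. The argument of [10] is conditional for this reason, and that of [11] requires small parameters. We control them by contours that adapt to the integration variables.

Section 2 collects the facts on $q$-bosons. Section 3 identifies a discrete two-time distribution with their counting statistics. Section 4 contains the reduction to strings, and section 5 proves the theorem. The convergence estimate is derived in appendix A.

## 2 Algebraic Bethe ansatz for $q$-bosons

### 2.1 Notation

Let $q=e^{-\varepsilon}$ and $(x)_n=\prod_{j=0}^{n-1}(1-q^jx)$. We put $1/(q)_n=0$ for $n<0$, and $\Gamma_q(v)=(1-q)^{1-v}(q)_\infty/(q^v)_\infty$. A bar denotes a set of variables and a star denotes complex conjugation.

An *alphabet* is a formal difference of multisets. Symmetric functions are evaluated on it through the power sums. A function of one variable is evaluated on it multiplicatively, so that $g(X-Y)=\prod g(x)/\prod g(y)$. The same convention applies to both arguments of
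$$\Pi(x,y)=\frac{1-qxy}{1-xy}.$$
The semi-infinite string with end $s$ is $[s]=\{s,qs,q^2s,\dots\}$. Products along strings telescope:
$$\Pi([s],y)=\frac1{1-sy},\qquad \Pi([s],[s'])=\frac1{(ss')_\infty}.\tag{2.1}$$

### 2.2 Bethe vectors

A configuration of $L$ bosons on $\mathbb Z$ is a sequence $\Lambda_1\ge\dots\ge\Lambda_L$, with occupation numbers $m_i$. The Bethe wave functions are the Hall–Littlewood polynomials $P_\Lambda(\bar u)$ with parameter $q$ [12]. Put $\mathbf b_\Lambda=\prod_{i\in\mathbb Z}(q)_{m_i}$. For a partition $\lambda$ of length $\ell(\lambda)$, put $b_\lambda=\prod_{i\ge1}(q)_{m_i}$. We need four facts from [13, Chapters III and VI].

*Cauchy identity.* For alphabets in the unit disc,
$$\sum_\lambda b_\lambda P_\lambda(X)P_\lambda(Y)=\Pi(X,Y).\tag{2.2}$$

*Orthogonality.* We have $\langle P_\Lambda(\bar u)P_{\Lambda'}(1/\bar u)\rangle_L=\delta_{\Lambda\Lambda'}/\mathbf b_\Lambda$, where
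$$\langle F\rangle_L=\frac1{L!}\oint F(\bar u)\,\frac{\prod_{i\ne j}(1-u_i/u_j)}{\prod_{i,j}(1-qu_i/u_j)}\prod_{j=1}^L\frac{du_j}{2\pi \mathrm iu_j}\tag{2.3}$$
and all $u_j$ run over one circle.

*Pieri rule.* Let $U$ be multiplication by $\Pi(a,\bar u)$, with $0<a<1$. In the basis $P_\Lambda$ it moves bosons to the right, at most one through each bond. Each crossed bond has weight $a$, and each site whose occupation grows from $m$ to $m+1$ has weight $1-q^{m+1}$. Multiplication $D$ by $\Pi(a,1/\bar u)$ is the mirror image of $U$.

*Macdonald's operator.* Let $g(0)=1$ and $g(\bar u)=\sum_\mu c_\mu P_\mu(\bar u)$. For $X=\{x_1,\dots,x_N\}$,
$$\frac{\det\big[x_i^{j-1}(g(x_i)-\varkappa q^{j-1})\big]}{\det[x_i^{j-1}]}=\sum_\mu c_\mu P_\mu(X)\,(\varkappa)_{N-\ell(\mu)}.\tag{2.4}$$

### 2.3 Composite model

Cut the lattice at the bond $(0,1)$. If $k$ bosons lie to the right of it, their positions are $\nu_i+1$ and the other positions are $-\mu_i$, for partitions $\nu,\mu$ padded with zeros. The symmetrization formula [13, III.2] gives
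$$P_\Lambda(\bar u)=\sum_{\substack{\bar u\mapsto\{\bar u_{\rm I},\bar u_{\rm II}\}\\ \#\bar u_{\rm I}=k}}P_\nu(\bar u_{\rm I})P_\mu(1/\bar u_{\rm II})\prod_{u\in\bar u_{\rm I}}\Big(u\prod_{u'\in\bar u_{\rm II}}\frac{u-qu'}{u-u'}\Big).\tag{2.5}$$

The operators $U$ and $D$ can be cut as well. Let $\beta|m\rangle=|m-1\rangle$, $\beta|0\rangle=0$ and $\beta^\dagger|m\rangle=(1-q^{m+1})|m+1\rangle$. Then $U$ and $D$ are products over sites of the matrices
$$\mathcal L=\begin{pmatrix}1&a\beta\\ \beta^\dagger&a\end{pmatrix},\qquad \mathcal L'=\begin{pmatrix}1&a\beta^\dagger\\ \beta&a\end{pmatrix},$$
whose indices $0,1$ count the crossings of the two adjacent bonds.

We write words in $U,D$ in the order in which the operators act. For bond labels $\alpha=(j,i)$ and $\alpha'=(j',i')$, put $T^{UD}_{\alpha\alpha'}=\mathcal L'_{ii'}\mathcal L_{jj'}$ and $T^{DU}_{\alpha\alpha'}=\mathcal L_{jj'}\mathcal L'_{ii'}$. The relation $\beta\beta^\dagger-q\beta^\dagger\beta=1-q$ gives $R\,T^{DU}=T^{UD}R$. Here $R$ is the identity on the labels $10$ and $01$, while on the labels $00,11$ it is
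$$\begin{pmatrix}p&1-p\\ 1-qp&qp\end{pmatrix},\qquad p=\frac{1-a^2}{1-qa^2}.$$

Let $\mathsf L_\alpha$ and $\mathsf R_\alpha$ be the products over the sites $\le0$ and $\ge1$, with label $\alpha$ on the cut and label $00$ at infinity. The weight $a^{i+j}$ of the cut is assigned to $\mathsf R_\alpha$. Multiply the local relations along each half-line. The term with label $11$ at the far end contains $a^2$ for every empty site, so it disappears. Since $a^{i+j}R_{\alpha\alpha'}$ is symmetric, we obtain
$$\mathsf R^{UD}_{\alpha'}=p^{-1}\sum_\alpha\mathsf R^{DU}_\alpha R_{\alpha\alpha'},\qquad \mathsf L^{DU}_\alpha=p^{-1}\sum_{\alpha'}R_{\alpha\alpha'}\mathsf L^{UD}_{\alpha'}.\tag{2.6}$$
The first relation underlies the results of Borodin, Bufetov and Wheeler [14] for space-like points. We use both halves to reach time-like points.

## 3 Representation for the two-time distribution

Consider the stochastic six-vertex model, written as an exclusion process in discrete time. Initially exactly the sites $\ge1$ are occupied. In each period we update all bonds $(2j,2j+1)$ and then all other bonds. At an updated bond, a particle jumps left with probability $p$, or right with probability $qp$, if the target is empty. Let $J_N$ be the number of particles on the sites $\le0$ after $N$ periods.

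Let $N=N_1+N_2$. Let $X$ and $X'$ consist of $N_1$ and $N_2$ copies of $a$. Define
$$\Psi(\Lambda)=\big\langle P_\Lambda(\bar u)\,\Pi(X,1/\bar u)\,\Pi(X',\bar u)\big\rangle_L,\qquad \mathbb M(\Lambda)=(q)_\infty\,p^{N^2}\,\mathbf b_\Lambda\Psi(\Lambda)^2,$$
with integration over the unit circle. Let $\mathbb M_k$ be the total mass of the configurations with $k$ bosons on the sites $\ge1$.

**Proposition 3.1.** *We have*
$$\mathbb M_k=\mathbb E\big[\mathbf 1(J_{N_1}=N_1-k)\,(q^{L-N+J_N+1})_\infty\big].\tag{3.1}$$
*The marginal of $\mathbb M$ on the partition $\lambda$ of positive positions is bounded by the Hall–Littlewood probability measure $p^{N_1^2}b_\lambda P_\lambda(X)^2$. The same holds for $\mu$, with $N_2$ and $X'$.*

*Proof.* Let $\Omega$ be the state with all bosons at the origin. By orthogonality, the amplitude of $\Omega\to\Lambda$ under $D^{N_2}U^{N_1}$ is $\mathbf b_\Lambda\Psi(\Lambda)$. The amplitude of $\Lambda\to\Omega$ under $D^{N_1}U^{N_2}$ is $(q)_L\Psi(\Lambda)$. Hence we consider the word $D^{N_2}U^{N_1}D^{N_1}U^{N_2}$ and fix its $2N$ labels on the cut.

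Place the letters at the sites $1-N,\dots,N$ of the exclusion process. A letter $U$ with label $j$ means occupation $1-j$, and a letter $D$ with label $i$ means occupation $i$. Then an exchange $DU\to UD$, with labels transformed by $R$, is exactly one bond update. The word $D^NU^N$ with zero labels is the initial state.

Our word is reached from $D^NU^N$ by $N_1^2$ exchanges, and $U^ND^N$ by $N^2-N_1^2$ more. These are the updates on which $J_{N_1}$ and $J_N$ depend. The labels of the letters $U$ on the sites $\le0$ add up to $N_1-J_{N_1}$ after the first stage, and to $N-J_N$ after the second. The first of these sums is $k$.

For the word $D^NU^N$, the right half of the boson lattice has weight $1$ if all labels vanish, and weight $0$ otherwise. By (2.6), its weight for our word is $p^{-N_1^2}$ times the probability of the labels.

For the word $U^ND^N$, no boson can visit the negative sites, since it could not return. Thus $N-J_N$ bosons leave the origin and come back, with weight $(q)_L/(q)_{L-N+J_N}$. By (2.6), the weight of the left half for our word is $p^{N_1^2-N^2}$ times the conditional expectation of this ratio given the labels. Summing over the labels gives (3.1).

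The ratio is at most $(q)_L/(q)_\infty$. By the Pieri rule, the weights of the right half with intermediate state $\lambda$ add up to $b_\lambda P_\lambda(X)^2$. This proves the bound for $\lambda$, and reflection proves it for $\mu$. $\square$

## 4 Summation over strings

### 4.1 One set of Bethe roots

We describe a block by the variables $s_i=-q^{v_i}$, writing $\zeta$ for those with $e_i=1$ and $\eta$ for the others. We identify it with the alphabet $A=\sum_ie_i[s_i]$. Put
$$\mathsf W(A)=\prod_i(q)_\infty\prod_{i\ne j}(s_i/s_j)_\infty^{e_ie_j},$$
$$\int F\,d\mathsf n^\omega_{k,X}(A)=\sum_{m\ge0}\frac1{m!\,(m+\omega)!}\oint F\,\mathsf W(A)\prod_i\Big((-s_i)^k\prod_{x\in X}(1-x/s_i)\Big)^{e_i}\frac{ds_i}{2\pi \mathrm is_i}.$$
The circle $|\eta|=\varrho$ encloses $X$, and $|\zeta|=\theta\varrho$ with $q<\theta<1$. The terms do not depend on $\theta$.

For $\theta$ close to $1$ and fixed $q$ we have
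$$|\mathsf W|\le C^mm^{2m}e^{-cm^2}.\tag{4.1}$$
To see this, take $\omega=0$ and split $(s)_\infty=(1-s)(qs)_\infty$. Up to $C^m$, the first factors give $|\det(1-\zeta_i/\eta_j)^{-1}|^2$. By the Cauchy–Binet formula and Hadamard's inequality, this is at most $C^mm^{2m}\theta^{m^2}$. The logarithm of the modulus of the second factors is
$$-\sum_{l\ge1}\frac{q^l}{l(1-q^l)}\operatorname{Re}\Big(\sum_ie_is_i^l\sum_je_js_j^{-l}\Big)\le m^2\sum_{l\ge1}\frac{q^l(\theta^{l/2}-\theta^{-l/2})^2}{l(1-q^l)}=O\big((1-\theta)^2m^2\big).$$
One extra variable changes the bound by $C^m$ only. Thus all series in this subsection converge uniformly.

**Proposition 4.1.** *Let $X$ be finite. Let $g$ be holomorphic and zero-free in a disc around $0$ containing $X$ and the contours, with $g(0)=1$. Then for $k\ge0$ and $\omega\in\{0,1\}$,*
$$(q)_\infty\big\langle (u_1\cdots u_k)^\omega\,\Pi(X,1/\bar u)\,g(\bar u)\big\rangle_k=\int g(X+A)\,d\mathsf n^\omega_{k,X}(A),\tag{4.2}$$
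*where the circle on the left encloses $X$.*

For $\omega=0$ this is a variant of the string expansions of Borodin–Corwin and Dimitrov [15], and at $q=0$ it is the Borodin–Okounkov identity [16].

*Proof.* Let $\omega=0$ first. Fix distinct $\eta_j$ and shrink the $\zeta$-contours one at a time. The poles are at $\zeta=q^l\eta_j$ with $l\ge1$, where $[\zeta]-[\eta_j]$ becomes minus a string of length $l$. On the circle of radius $q^l\theta\varrho$ the integrand is $O(C^lq^{l^2/2})$, so the origin does not contribute.

Put $E(s)=(s)_\infty(1/s)_\infty$. Once $\zeta_1=q^l\eta_j$, the zeros of $E(\zeta_i/\zeta_1)$ cancel the poles of the other $\zeta_i$ on the same string. Hence only $m!$ assignments survive, with one $\zeta$ for each $\eta$. They contribute equally, so take $\zeta_i=q^{l_i}\eta_i$. We have
$$\operatorname*{res}_{s=q^l}\frac{(q)_\infty^2}{sE(s)}=\frac{(-1)^lq^{l(l+1)/2}}{1-q^l},\qquad \frac{E(\zeta_i/\zeta_j)E(\eta_i/\eta_j)}{E(\zeta_i/\eta_j)E(\eta_i/\zeta_j)}=q^{l_il_j}\frac{(\zeta_i-\zeta_j)(\eta_i-\eta_j)}{(\zeta_i-\eta_j)(\eta_i-\zeta_j)}.$$
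These factors form a Cauchy determinant. Therefore the right side of (4.2) equals
$$g(X)\sum_{M\ge0}(-1)^Mq^{M(M+1)/2+kM}d_M,\tag{4.3}$$
where $\sum_Md_M\varkappa^M=\det(1+K)$ for small $\varkappa$. The kernel, with respect to $d\eta'/2\pi \mathrm i\eta'$, is
$$K(\eta,\eta')=\sum_{l\ge1}\frac{G(q^l\eta)}{G(\eta)}\frac{\varkappa^l}{1-q^l\eta/\eta'},\qquad G(u)=g([u])\prod_{x\in X}(1-x/u).$$

To compute this determinant, we may assume that $X$ has $N$ distinct points. Let $\mathcal H$ be the Hardy space of the disc $|u|<\varrho$, and let $P_+$ be the projection onto it. Put $\Delta(u)=\prod_{x\in X}(u-x)$ and
$$(\mathsf VF)(u)=F(u)-\varkappa q^{-N}F(qu)/g(u).$$
Expanding $\mathsf V^{-1}$ in a geometric series gives $\det(1+K)=\det_{\mathcal H}(P_+\Delta^{-1}\mathsf V^{-1}\Delta)$. This is the first diagonal minor of $\mathsf V^{-1}$ in the decomposition of $\mathcal H$ into $\Delta\mathcal H$ and the polynomials of degree $<N$. By Jacobi's identity, it equals the second diagonal minor of $\mathsf V$ divided by $\det\mathsf V$.

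The operator $\mathsf V-1$ is trace class and triangular, so $\det\mathsf V=(\varkappa q^{-N})_\infty$. Reduction modulo $\Delta$ is evaluation at the points of $X$, so the second minor is computed by (2.4). We find
$$g(X)\det(1+K)=\sum_\mu\frac{c_\mu P_\mu(X)}{(\varkappa q^{-\ell(\mu)})_\infty},\qquad g(X)\,d_M=\sum_\mu c_\mu P_\mu(X)\frac{q^{-M\ell(\mu)}}{(q)_M}.\tag{4.4}$$
By Euler's identity, (4.3) becomes $\sum_\mu c_\mu P_\mu(X)(q^{k+1-\ell(\mu)})_\infty$. By (2.2) and orthogonality, this is the left side of (4.2).

For $\omega=1$, use the case just proved with $X+[\xi]$ and $g(u)(1-u/\xi')$. The infinite string is allowed as a limit of finite ones. Choose $\theta\varrho<|\xi|<|\xi'|<\varrho$, and let the $\eta$-circle pass between $\xi$ and $\xi'$. On the left, each $u$ acquires the factor $(1-u/\xi')/(1-\xi/u)$, which tends to $-u/\xi$ as $\xi'\to\xi$. On the right we acquire
$$(\xi/\xi')_\infty\;g([\xi])\prod_{x\in X}(1-x/\xi')\prod_i\big((\xi/s_i)_\infty(s_i/\xi')_\infty\big)^{e_i}.$$

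Move the $\eta$-circle out to radius $\varrho$. At most one $\eta$ can be caught by the pole at $\xi'$, because $\mathsf W$ vanishes when two of them coincide. Now let $\xi'\to\xi$. The terms without a residue are killed by $(\xi/\xi')_\infty$. In the other terms this factor cancels, and the last product over the remaining variables cancels their interaction with $\eta=\xi'$ in $\mathsf W$. The residue supplies $1/(q)_\infty$, and there are $m$ choices of $\eta$. What remains is $(-\xi)^{-k}$ times the series with $\omega=1$. $\square$

### 4.2 Wave function of the composite model

**Corollary 4.1.** *For $0\le k\le L$,*
$$(q)_\infty^2\Psi(\Lambda)=\Pi(X,X')\iint\frac{P_\nu(X+A)\,P_\mu(X'+B)}{\Pi(A,B)}\,d\mathsf n^0_{L-k,X'}(B)\,d\mathsf n^1_{k,X}(A).\tag{4.5}$$
*The right side vanishes if $\ell(\nu)>k$ or $\ell(\mu)>L-k$.*

*Proof.* Insert (2.5) into the definition of $\Psi$. All partitions of $\bar u$ contribute equally. Rename $\bar u_{\rm I}$ as $\bar u$ and $1/\bar u_{\rm II}$ as $\bar u'$. Then
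$$\Psi=\Big\langle\Big\langle u_1\cdots u_k\,P_\nu(\bar u)P_\mu(\bar u')\,\frac{\Pi(X,1/\bar u)\,\Pi(X',\bar u)\,\Pi(X',1/\bar u')\,\Pi(X,\bar u')}{\Pi(\bar u,\bar u')}\Big\rangle_k\Big\rangle_{L-k}.$$
A factor $P_\nu$ may be inserted on both sides of (4.2): multiply $g$ by $\Pi(Y,\cdot)$ and extract a coefficient using (2.2). Apply (4.2) to $\bar u$ with $g=\Pi(X'-\bar u',\cdot)$, after shrinking its circle slightly. Then apply it to $\bar u'$ with $g=1/\Pi(A,\cdot)$. The last assertion holds because $P_\nu(\bar u)P_\mu(\bar u')$ is then zero. $\square$

## 5 Two-time distribution of the KPZ equation

From now on
$$\rho=\frac{1-a}{1+a}=\varepsilon^{10},\qquad N_j=\lfloor2\tau_j\varepsilon^{-13}\rfloor,\qquad \tau_j^\varepsilon=\tfrac12N_j\rho\varepsilon^3\to\tau_j.$$
Choose $L$ so that $r_\varepsilon=\varepsilon(L-N+N\rho)\to r$. Associate with $k$ the numbers
$$h_1=\varepsilon(k-N_1+N_1\rho)-\log(1-q),\qquad h_2=r_\varepsilon-h_1.$$
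Put
$$\chi(v)=\frac{a+q^v}{1+aq^v},\qquad \varphi(v)=\frac2{\varepsilon^3}\big(\varepsilon v+\rho^{-1}\log\chi(v)\big).$$
Then
$$\varphi'(v)=\frac{2(1-\rho^2)}{\varepsilon^2\big(\coth^2(\varepsilon v/2)-\rho^2\big)},\tag{5.1}$$
so $\varphi(v)\to v^3/6$ locally uniformly. With $a=e^{-\alpha}$ we also have
$$-\log|\chi(x+\mathrm iy)|=\operatorname{artanh}\frac{\sinh\alpha\,\sinh\varepsilon x}{\cosh\alpha\,\cosh\varepsilon x+\cos\varepsilon y}.$$
Using $\operatorname{artanh}s\ge s$ and $\rho=\sinh\alpha/(1+\cosh\alpha)$, we get
$$\operatorname{Re}\varphi(x+\mathrm iy)\le C-cxy^2\qquad(0\le x\le\tfrac12,\ |y|\le\pi/\varepsilon).\tag{5.2}$$
Here and below the constants do not depend on $\varepsilon$.

### 5.1 The series at finite $q$

Define $S_\varepsilon$ by (1.1) and (1.2) with the following replacements:

- $\Gamma$ by $\Gamma_q$, which defines $\mathcal W_q$ and $\mathcal C_q$;
- $\tau_jv^3/6$ by $\tau_j^\varepsilon\varphi(v)$;
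- $dv$ by $\varepsilon\,dv/(1-q)$.

The integration is over one period $|y|\le\pi/\varepsilon$ of the integrand. If $A\cup B$ has $n$ variables, we use the contours
$$\operatorname{Re}z=\tfrac12,\qquad \operatorname{Re}w=\tfrac14n^{-10}(1+y^2)^{-11},\tag{5.3}$$
and similarly for $A'\cup B'$. They are reached from the circles of section 4 without crossing poles.

Let $\mathcal K(A)=\mathcal C_q(A,A^*)>0$ and
$$\mathcal J(A,B)=|\mathcal W_q(A)\mathcal W_q(B)|\,\frac{\sqrt{\mathcal K(A)\mathcal K(B)}}{|\mathcal C_q(A,B)|}\prod_{i\in A\cup B}\frac{\varepsilon}{1-q}\Big|e^{e_i(\tau\varphi(v_i)-hv_i)}\Big|.$$
Here $(\tau,h)$ is $(\tau_1^\varepsilon,h_1)$ on $A$ and $(\tau_2^\varepsilon,h_2)$ on $B$.

**Proposition 5.1.** *The following hold uniformly for small $\varepsilon$ and bounded $h_1,h_2$.*

*(i) On the contours (5.3), $\mathcal J\le C_n\exp(-\sum_i|y_i|^{0.01})$. At $\varepsilon=0$ this also holds for $w$ anywhere between (5.3) and the contour of (1.1).*

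*(ii) For large $n$, the contours can be deformed without crossing poles to a cycle on which $\int\mathcal J\,|dv|\le\exp(-n^{1.01})$.*

The proof is given in appendix A.

Let $\widetilde{\mathbb M}_k$ be defined like $\mathbb M_k$, with the extra weight $(q^{m_0+1})_\infty(q^{m_1+1})_\infty$.

**Proposition 5.2.** *For small $\varepsilon$ and bounded $h_1$, we have $\widetilde{\mathbb M}_k=(1-q)S_\varepsilon(h_1,h_2)$.*

*Proof.* The extra weight turns $\mathbf b_\Lambda$ into $(q)_\infty^2b_\nu b_\mu$, so
$$\widetilde{\mathbb M}_k=(q)_\infty^3p^{N^2}\sum_{\nu,\mu}b_\nu b_\mu\Psi^2.$$
Insert (4.5) twice and sum over $\nu,\mu$ by (2.2). Since $\Pi(X+X',X+X')=p^{-N^2}$, the result is $(q)_\infty^{-1}$ times the integral of
$$\frac{\Pi(A,A')\,\Pi(B,B')}{\Pi(A,B)\,\Pi(A',B')}\,\Pi(X,A+A')\,\Pi(X',B+B')$$
against the four measures $d\mathsf n$.

Put $\gamma=(1-q)(q)_\infty$ and $|A|=\sum e_iv_i$. For blocks $A,B$ of charges $\omega,\omega'$, formula (2.1) gives
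$$\mathsf W(A)\prod\frac{ds_i}{2\pi\mathrm is_i}=\gamma^\omega\,\mathcal W_q(A)\prod\frac{\varepsilon}{1-q}\frac{dv_i}{2\pi\mathrm i},\qquad \Pi(A,B)=\gamma^{-\omega\omega'}(1-q)^{\omega'|A|+\omega|B|}\,\mathcal C_q(A,B).$$
Moreover, $(-s)^k(1-a/s)^{N_1}\Pi(X,[s])=q^{(k-N_1)v}\chi(v)^{N_1}$, and similarly for $X'$. Collecting these factors gives $\gamma(q)_\infty^{-1}S_\varepsilon=(1-q)S_\varepsilon$.

It remains to justify the interchange of summations. Regard each term of (4.5) as a vector in $\ell^2(b_\nu b_\mu)$. By (2.2), the norm of its integrand is at most $\mathcal J(A,B)$ times a constant independent of $A$ and $B$. By Proposition 5.1, the series (4.5) converges absolutely in this Hilbert space, so its square can be expanded. $\square$

By the Cauchy–Schwarz inequality in the same space, the integrand of $S_\varepsilon$ is bounded by $\mathcal J(A,B)\mathcal J(A',B')$. Part (i) of Proposition 5.1 now gives convergence of each term as $\varepsilon\to0$. It also lets us move the limiting contours to those of (1.1). Part (ii) bounds the tails of the series. Hence
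$$S_\varepsilon\to S\quad\text{locally uniformly},\tag{5.4}$$
and the convergence assertions of the theorem follow.

### 5.2 The two sites at the cut

**Lemma 5.1.** *The sum of $\mathbb M_k-\widetilde{\mathbb M}_k\ge0$ over all $k$ with $h_1$ in a bounded set is $O(\varepsilon)$.*

*Proof.* Let $\mathbb E$ refer here to the Hall–Littlewood measures of Proposition 3.1. Put $\mathsf Z(\lambda)=q^{N_1-N_1\rho-\ell(\lambda)}/(1-q)$, and define $\mathsf Z(\mu)$ in the same way with $N_2$. Then
$$\mathsf Z(\lambda)=e^{h_1},\qquad q^{m_0}=(1-q)^2e^{-r_\varepsilon}\mathsf Z(\lambda)\mathsf Z(\mu).$$
Since $1-(q^{m+1})_\infty\le q^m/(1-q)$, the sum in question is at most
$$C\varepsilon\,\mathbb E\,\mathsf Z(\mu)+C\varepsilon^{-1}\,\mathbb E\big[\mathsf Z(\lambda)q^{m_1}\big].\tag{5.5}$$

Take $g=\Pi(X,\cdot)$ in the definition of $G$, and let
$$I_j=\oint(-\eta)^j\frac{G(q\eta)}{G(\eta)}\frac{d\eta}{2\pi\mathrm i\eta}.$$
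Formula (4.4) with $M=1$ says that $I_0=\mathbb Eq^{-\ell(\lambda)}$. Now use the same formula with $g=\Pi(X+\xi,\cdot)$ and differentiate at $\xi=0$. By the Pieri rule, only the boxes that change the length contribute, and
$$I_1=p^{N_1^2}\sum_{\lambda:\,m_1\ge1}q^{-\ell(\lambda)}b_\lambda P_\lambda(X)P_{\lambda^-}(X).$$
Here $\lambda^-$ is $\lambda$ with one part $1$ removed. As $b_\lambda=(1-q^{m_1})b_{\lambda^-}$, the Cauchy–Schwarz inequality gives $I_1^2\le q^{-1}I_0\,\mathbb E[q^{-\ell(\lambda)}(1-q^{m_1})]$. Therefore
$$\mathbb E[\mathsf Z(\lambda)q^{m_1}]\le\big(1-qI_1^2/I_0^2\big)\,\mathbb E\,\mathsf Z(\lambda).$$

On the circle $\eta=-q^{-1/2+\mathrm iy}$ we have
$$q^{j/2}I_j=\varepsilon\,q^{N_1\rho-N_1}\int_{-\pi/\varepsilon}^{\pi/\varepsilon}\cos(j\varepsilon y)\,e^{2\tau_1^\varepsilon\operatorname{Re}\varphi(1/2+\mathrm iy)}\frac{dy}{2\pi}.$$
The exponential has a Gaussian bound by (5.2) and a positive limit. Thus $\mathbb E\,\mathsf Z(\lambda)=O(1)$ and $1-qI_1^2/I_0^2=O(\varepsilon^2)$. Likewise $\mathbb E\,\mathsf Z(\mu)=O(1)$, so (5.5) is $O(\varepsilon)$. $\square$

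### 5.3 Continuum limit

Let $J(T)$ be the current of the continuous-time exclusion process with left rate $1$, right rate $q$ and the same initial state. Its Hopf–Cole transform converges to $Z$ as a process at positive times [2, section 1.4]. In our normalization, with $T_j=8t_j/(\varepsilon^3(1-q))$, this gives the joint convergence in law
$$\varepsilon^{-1}q^{J(T_j)}e^{(1-\sqrt q)^2T_j}\Rightarrow Z(t_j,0),\qquad j=1,2.\tag{5.6}$$
Note that $(1-\sqrt q)^2T_j=2t_j\varepsilon^{-2}-t_j/24+o(1)$.

To compare the two processes we need a quantitative form of the limit in [17]. Give each bond a Poisson clock of rate $1$. When it rings, a possible left jump is made, or a possible right jump is made with probability $q$. Cut time into intervals of length $p=O(\varepsilon^9)$. For each bond and interval, couple the number of rings with a Bernoulli variable of mean $p$. A mismatch, or rings on two adjacent bonds, has probability $O(p^2)$.

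With probability tending to one, nothing moves outside $[-2T_2,2T_2]$ up to time $T_2+1$. On this event the two processes agree at the multiples of $p$, except with probability $O(T_2^2p)=O(\varepsilon)$. Also $N_1p=T_1+o(1)$ and $Np=T_2+o(1)$. Thus (5.6) implies
$$\big(\varepsilon(N_1\rho-J_{N_1})-\log(1-q),\ \ \varepsilon(N\rho-J_N)-\log(1-q)\big)\Rightarrow(H_1,H_2).$$

Denote the left side by $(H_1^\varepsilon,H_2^\varepsilon)$. Formula (3.1) reads
$$\sum_kf(h_1)\,\mathbb M_k=\mathbb E\Big[f(H^\varepsilon_1)\,\big(q(1-q)e^{H_2^\varepsilon-r_\varepsilon}\big)_\infty\Big].$$
The last factor lies in $[0,1]$, and $(q(1-q)s)_\infty\to e^{-s}$ locally uniformly. So the expectation tends to the left side of (1.3).

By Lemma 5.1 and Proposition 5.2, the same sum equals
$$(1-q)\sum_kf(h_1)\,S_\varepsilon(h_1,r_\varepsilon-h_1)+O(\varepsilon).$$
The values of $h_1$ have spacing $\varepsilon$. By (5.4), this Riemann sum tends to the right side of (1.3). The theorem is proved. $\square$

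## Conclusion

We have found the joint law of the narrow wedge KPZ height at two finite times. The composite model turns this law into the squared norm of a $q$-boson wave function. Each half of the wave function reduces to strings, which accounts for the four blocks in (1.2).

The result concerns two points on a common ray from the origin. For other positions the amplitude of section 3 is a scalar product of two different vectors, and our estimate does not apply as it stands. This case and the case of three or more times are not treated here.

## A Convergence of the series

### A.1 Preliminary estimates

The $y_i$ lie on a circle of length $2\pi/\varepsilon$, and $|y|$ is the distance to $0$. In this appendix $k$ is a Fourier variable, and $\int d_\varepsilon k$ means $\varepsilon\sum_{k=\varepsilon,2\varepsilon,\dots}$. The symbols $\sum_z$ and $\sum_w$ denote sums over the two types of variables.

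Replacing $B$ by $B^*$, which does not affect the factors depending on $B$ alone, we have
$$\mathcal J=|\mathcal W_q(A)|\mathcal K(A)\cdot|\mathcal W_q(B)|\mathcal K(B)\cdot\mathcal K(A\cup B)^{-1/2}\cdot e^{O(n)}\prod_ie^{e_i\tau\operatorname{Re}\varphi(v_i)}.\tag{A.1}$$

On the $w$-contour $\operatorname{Re}\varphi$ is bounded. Indeed, it vanishes on the imaginary axis. Between the axis and the contour, (5.1) gives $|\varphi'|\le C(1+y^2)$ for $|y|\le1/\varepsilon$, and $|\varphi'|\le C(\varepsilon\rho)^{-2}\le C|y|^{22}$ otherwise. At $\varepsilon=0$ the function $\operatorname{Re}w^3$ is bounded in the whole region of part (i).

For $x>0$,
$$\log|\Gamma_q(x+\mathrm iy)|=(\text{affine in }x)+\int\frac{e^{-kx}\cos ky}{k(1-e^{-k})}\,d_\varepsilon k.\tag{A.2}$$
Subtract the value at $y=0$ and compare the kernel with $k^{-2}$. For $0<x\le2$ this gives
$$\log|\Gamma_q(x+\mathrm iy)|=-\mathsf c(y)+O\big(\log(2+|y|)+|\log x|\big),\tag{A.3}$$
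where
$$\mathsf c(y)=\int\frac{1-\cos ky}{k^2}\,d_\varepsilon k=\frac{\pi|y|}2-\frac{\varepsilon y^2}4.$$
At $\varepsilon=0$ this is Stirling's formula.

Single out one variable $z_0$ of $A$, and put $A_0=A\setminus z_0$ and $F=A_0\cup B$. The sets $A_0,B,F$ have total charge zero. Write $\hat F(k)=\sum_Fe_ie^{-\mathrm iky_i}$, and likewise $\hat A_0$ and $\hat B$. Put $\mathcal E^2=\int k^{-2}|\hat F|^2d_\varepsilon k$. By Parseval's identity, for Lipschitz $V$ on the circle,
$$\Big|\sum_Fe_iV(y_i)\Big|\le\mathcal E\,\|V'\|_{L^2}.\tag{A.4}$$

Let $y_*$ be the largest $|y_i|$ among the $z$'s. Truncate $\mathsf c(y-y_0)$ at its largest value on the $z$'s. This can only increase $\sum_Fe_i\mathsf c(y_i-y_0)$, so by (A.4) this sum is at most $C\mathcal E\sqrt{y_*}$. From now on let $V(y)=(1+|y|)^{0.01}$. Then (A.4) gives $\sum_wV\le\sum_zV+C\mathcal E$. Together,
$$\sum_Fe_i\mathsf c(y_i-y_0)\le\tfrac18\mathcal E^2-2\sum_iV(y_i)+C\sum_zV(y_i)+Cy_*.\tag{A.5}$$

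*Proof of (i).* Use $\Gamma_q(v)=\Gamma_q(1+v)(1-q)/(1-q^v)$ in $\mathcal W_q$, and apply (A.3) and (5.2). For fixed $n$ we obtain
$$\log\mathcal J\le\tfrac12\sum_{i,j\in A\cup B}e_ie_j\mathsf c(y_i-y_j)-c\sum_zy_i^2+C_n\sum_i\log(2+|y_i|).$$
The first term equals $-\frac12\mathcal E^2+\sum_Fe_i\mathsf c(y_i-y_0)$. Now (A.5) gives the claim. $\square$

### A.2 Choice of the cycle

In part (ii) the logarithmic corrections to (A.3) matter, because there are $n^2$ of them. They act on each $z$ through the potential
$$\sigma(y)=-\int\frac{\operatorname{Re}\big(\hat A_0(k)e^{\mathrm iky}\big)}{e^k-1}\,d_\varepsilon k.$$
We move a $z$ to the right wherever this lowers the integrand.

Put $\delta_0=n^{-0.65}$, $\delta_1=n^{-0.3}$ and $\sigma_\pm=\max(\pm\sigma,0)$. Keep the $w$'s on (5.3), put $x_0=\delta_0$, and give the other $z$'s the real parts
$$x_i=\delta_0+\delta_1\min\big(1,\sigma_-(y_i)\big)\ \text{ in }A_0,\qquad x_i=\delta_0+\delta_1\min\big(1,\sigma_+(y_i)\big)\ \text{ in }B.\tag{A.6}$$
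This is a Lipschitz cycle parametrized by the $y_i$. Linear interpolation to (5.3) preserves $0<\operatorname{Re}w<\operatorname{Re}z\le\frac12$, so no pole is crossed. All derivatives $\partial x_i/\partial y_j$ are $O(n)$, hence the Jacobian is at most $e^{Cn\log n}$.

We measure errors by $\mathcal R=n\log(n+\sum_i|y_i|)$, and put
$$\mathcal N^2=\int\frac{|\hat A_0|^2}{e^k-1}\,d_\varepsilon k=-\sum_{A_0}e_i\sigma(y_i).$$

### A.3 Estimate of the integrand

*Rational factors.* In $|\mathcal W_q|\mathcal K$ write again $\Gamma_q(v)=\Gamma_q(1+v)(1-q)/(1-q^v)$. For each block, the logarithm of the rational factors is $\sum_{i<j}e_ie_j\log(1-g_{ij})+O(\mathcal R)$, where
$$g_{ij}=\frac{\sinh\varepsilon x_i\,\sinh\varepsilon x_j}{|\sinh\frac\varepsilon2(v_i+v_j^*)|^2}\asymp\frac{x_ix_j}{(x_i+x_j)^2+|y_i-y_j|^2}.$$
For a pair $z,w$ we have $g_{ij}=O(n^{-9})$, and pairs $w,w$ contribute negatively. Let $\mathcal P$ be the sum of $g_{ij}$ over ordered pairs of $z$'s from the same block, including $i=j$. The two blocks then contribute at most
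$$-\tfrac12\mathcal P+C\mathcal R.\tag{A.7}$$

*Gamma factors.* The rest of $\log(|\mathcal W_q|\mathcal K)$ is
$$\sum_{i,j}e_ie_j\log\left|\frac{\Gamma_q(1+v_i+v_j^*)}{\Gamma_q(1+v_i-v_j)}\right|.$$
By (A.3), the terms containing $z_0$ add up to $O(\mathcal R)$. For the block $A_0$, neutrality removes the affine part of (A.2), and the sum equals
$$-2\int\frac{\operatorname{Re}\big[(\hat A_0-k\mathsf d)\,\mathsf d_1^*\big]}{e^k-1}\,d_\varepsilon k,\tag{A.8}$$
where
$$\mathsf d=\sum_{A_0}e_i\frac{1-e^{-kx_i}}k\,e^{-\mathrm iky_i},\qquad \mathsf d_1=\sum_{A_0}e_i\frac{\sinh kx_i}k\,e^{-\mathrm iky_i}.$$
The same formula holds for $B$. Since $x_i\le2\delta_1$,
$$\Big|\mathsf d_1-\sum e_ix_ie^{-\mathrm iky_i}\Big|\le Cn^{0.1}k^2e^{k/4},\qquad |\mathsf d_1-\mathsf d|\le Cn^{0.4}ke^{k/4}.$$

Let $\mathcal D=\|\mathsf d_{A_0}\|+\|\mathsf d_B\|+n^{0.4}$, with norms in $L^2(d_\varepsilon k)$. Substitute $\hat B=\hat F-\hat A_0$ and use the Cauchy–Schwarz inequality. The expressions (A.8) for the two blocks add up to at most
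$$2\Sigma+C\big(n^{0.1}\mathcal N+\mathcal D^2+\mathcal D\mathcal E\big),\qquad \Sigma=\sum_{A_0}e_ix_i\sigma(y_i)-\sum_Be_ix_i\sigma(y_i).\tag{A.9}$$

We claim that
$$\mathcal D^2\le C\delta_1(\log n)\,\mathcal P+Cn.\tag{A.10}$$
The $w$'s contribute $O(1)$ to the norms. For the $z$'s, write $(1-e^{-kx})/k=\int_0^xe^{-ks}ds$ and use $\operatorname{Re}\int e^{-kv}d_\varepsilon k\le C\operatorname{Re}v/|v|^2$. A pair $i,j$ then contributes at most
$$C\int_0^{x_i}\!\!\int_0^{x_j}\frac{(s+s')\,ds\,ds'}{(s+s')^2+|y_i-y_j|^2}\le C\delta_1(\log n)\,g_{ij}.$$
The last inequality is checked separately for $|y_i-y_j|$ above and below $x_i+x_j$. This proves (A.10).

*The joint factor.* By (A.2) and $k(1-e^{-k})\le k^2$,
$$\log\mathcal K(F)=\int\frac{|\hat F-k(\mathsf d_{A_0}+\mathsf d_B)|^2}{k(1-e^{-k})}\,d_\varepsilon k\ge\tfrac12\mathcal E^2-\mathcal D^2.$$
Restoring $z_0$ by (A.3), we get
$$-\tfrac12\log\mathcal K(A\cup B)\le-\tfrac14\mathcal E^2+\mathcal D^2+\sum_Fe_i\mathsf c(y_i-y_0)+C\mathcal R.\tag{A.11}$$

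*The term $\Sigma$.* Let $\mathcal G=\sum_{z\in A_0}\sigma_-(y_i)+\sum_{z\in B}\sigma_+(y_i)$. The choice (A.6) gives
$$\Sigma\le n\delta_0\|\sigma\|_\infty+n\delta_1-\delta_1\mathcal G.$$
On the other hand,
$$\mathcal N^2=\sum_{A_0}e_i\sigma_-(y_i)+\sum_Be_i\sigma_+(y_i)-\sum_Fe_i\sigma_+(y_i)\le\mathcal G+C\mathcal E\mathcal N.$$
Here we dropped the nonpositive contributions of the $w$'s to the first two sums. For the third we used (A.4) and $\|\sigma'\|_{L^2}\le C\mathcal N$. Hence $\mathcal G\ge\frac12\mathcal N^2-C\mathcal E^2$.

Next, $|\hat A_0|\le k\sum|y_i|$ by neutrality. Splitting the integral for $\sigma$ at $k=(2+\sum|y_i|)^{-1}$ gives $\|\sigma\|_\infty\le1+C\mathcal N\sqrt{\mathcal R/n}$. Since $(n\delta_0)^2/\delta_1=n$, maximizing over $\mathcal N$ yields
$$2\Sigma+Cn^{0.1}\mathcal N\le C\delta_1\mathcal E^2+C\mathcal R.\tag{A.12}$$

*Proof of (ii).* Insert (5.2), (A.7) and (A.9)–(A.12) into (A.1). For large $n$,
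$$\log\mathcal J\le-\tfrac14\mathcal P-\tfrac18\mathcal E^2-c\delta_0\sum_zy_i^2+\sum_Fe_i\mathsf c(y_i-y_0)+C\mathcal R.$$
Apply (A.5) together with the elementary bounds
$$C\mathcal R\le\max_iV(y_i)+C'n\log n,\qquad CV(y)\le\tfrac c4\delta_0y^2+C'n^{0.004},\qquad Cy_*\le\tfrac c4\delta_0y_*^2+C'/\delta_0.$$
We arrive at
$$\log\mathcal J\le-\tfrac14\mathcal P-\tfrac c2\delta_0\sum_zy_i^2-\sum_iV(y_i)+Cn^{1.004}.\tag{A.13}$$

There are at least $n/2$ variables $z$. If $n/4$ of them have $|y_i|>n^{1/3}$, then $\delta_0\sum_zy_i^2\ge\delta_0n^{5/3}/4$.

Otherwise, for some $s\ge\delta_0$, at least $cn/\log n$ of them lie in one block and satisfy $|y_i|\le n^{1/3}$ and $s\le x_i\le2s$. Cut the range $|y|\le n^{1/3}$ into intervals of length $s$. Two such variables in one interval have $g_{ij}\ge c$. Counting these pairs gives $\mathcal P\ge c\delta_0n^{5/3}/\log^2n$.

In both cases the first two terms of (A.13) add up to at most $-cn^{61/60}/\log^2n$. The integration of $e^{-\sum V(y_i)}$ and the Jacobian cost only $e^{Cn\log n}$. Since $61/60>1.01$, part (ii) follows. $\square$
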